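\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\newcommand{\Hy}{\mathbb H}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cG}{\mathcal G}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ep}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Ent}{Ent}

\title{Harmonic Map Heat Flow from a Hyperbolic Spin System\\ at Fixed Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
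\maketitle

\begin{abstract}
The order parameter of a spin system with a broken continuous symmetry is expected to relax by the harmonic map heat flow. Earlier derivations from lattice dynamics send the temperature to zero with the lattice spacing. We prove the hydrodynamic limit at \emph{every fixed temperature} for the Langevin dynamics of the three-dimensional nearest-neighbor sigma model with hyperbolic target and heat kernel action. For initial laws of asymptotically minimal free energy, local equilibrium holds at all later macroscopic times, and the profile solves the Eells--Sampson flow. The coefficient of the flow is the product of a renormalized stiffness and a Green--Kubo mobility. The system is non-gradient and its Gibbs states are massless. The main step is to show, without a mixing hypothesis, that stationary closed forms are limits of exact ones.
\end{abstract}

\tableofcontents

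\section{Introduction}

Gao, Kirkpatrick, Marzuola, Mattingly and Newhall \cite{GKMMN} derived the harmonic map heat flow from the Metropolis--Hastings dynamics of the XY and Heisenberg chains. They pass first to a Langevin system, and then let the number $N$ of spins grow at inverse temperature $\beta=N^\gamma$, $\gamma>13$. They cool the system because, as they explain, the hydrodynamic limit of these models is not fully understood. In their regime the spins stay close to a smooth map. At fixed temperature, neighboring spins are at distance of order one, and the map is visible only in averages. The coefficient of its equation then has to be produced by the fluctuations.

We carry out the fixed temperature limit for spins in the hyperbolic space $\Hy$ of dimension $m+1\ge2$. Let $p$ be the heat kernel of $\frac12\Delta_\Hy$ at time $1/\beta$. On $\T_N=(\Z/N\Z)^3$ the Hamiltonian is the heat kernel (or Villain) discretization of the Dirichlet energy,
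\begin{equation}\label{eq:H}
 H=\sum_{\langle x,y\rangle}V\big(d(\sigma_x,\sigma_y)\big),\qquad V(d)=-\log p=\tfrac\beta2d^2+O(1+d).
\end{equation}
The Langevin system has generator
\begin{equation}\label{eq:L}
 \mathcal L=\sum_x\big(\Delta_x-\ip{D_xH}{D_x}\big),
\end{equation}
where $D_x$ and $\Delta_x$ are the gradient and Laplacian in the spin $\sigma_x$. We show that for every $\beta>0$ the macroscopic profile at time $N^2\tau$ solves
\begin{equation}\label{eq:flow}
 \partial_\tau v=\kappa\rho\,\mathcal T(v),\qquad v:[0,\infty)\times\T^3\to\Hy ,
\end{equation}
with positive constants $\kappa,\rho$ given by variational formulas. Here $\mathcal T(v)$ is the tension field, the tangential part of $\Delta v$ in the hyperboloid model. Smooth initial data give a global smooth solution \cite{ES}. To our knowledge, a harmonic map heat flow into a curved target has not previously been derived from a short-range lattice dynamics at fixed temperature.

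The closest result at fixed temperature is that of Funaki and Spohn \cite{FS} for real-valued fields with convex interaction. Spatially correlated noise for sphere-valued spins is studied in \cite{GMMN}, and the relation between low temperature Gibbs measures and lattice harmonic maps in \cite{GdM}. The hyperbolic sigma model comes from the theory of disordered electrons. Spencer and Zirnbauer \cite{SZ} proved symmetry breaking for it in three dimensions. They observed that in horospherical coordinates one field is conditionally Gaussian and the other has a convex effective action; see also \cite{DSZ}. We use their observation throughout. The general plan combines Yau's relative entropy method \cite{Yau} with Varadhan's non-gradient method \cite{Var}.

There are three difficulties. First, a smooth profile costs free energy of order $N$, far below the volume order for which entropy methods were designed \cite{GPV,Yau}. Currents have mean of order $1/N$ and fluctuations of order one. We compute them by homogenizing the Gaussian field in several horospherical charts.

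Second, the mobility requires a decomposition of closed forms. The known proofs rest on spectral gap or mixing estimates \cite{Var,VY,BS}, whereas our states have long-range correlations. We use instead a localization identity for the Laplacian on one-forms of \cite{HS}. It is then enough to show that the potential of a closed form is concentrated with \emph{positive} probability.

Third, the target is not compact, and small regions where the spins are very far away can transmit a force. We bound this force by the excess free energy.

The paper is organized as follows. Section \ref{sec:results} states the results. Section \ref{sec:local} proves local equilibrium, and Section \ref{sec:static} computes the free energy and the force. Section \ref{sec:forms} treats closed forms, and Section \ref{sec:PDE} proves the hydrodynamic limit. Section \ref{sec:conclusion} concludes, and two technical lemmas are proved in the Appendix.

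\begin{remark}
We do not settle the fixed temperature problem for the sphere-valued models of \cite{GKMMN}. The proof uses the hyperbolic target, the heat kernel action and the space dimension three.
\end{remark}

\section{Main Results}\label{sec:results}

Fix $m\ge1$ and $\beta>0$. Constants $C$ may depend on them and on fixed smooth data. We write $\Av$ for the average over $x\in\T_N$, or over an indicated set. The shift by $x$ is $\theta_x$, and $B_\ell(x)$ is the cube of radius $\ell$ about $x$, with $B_\ell=B_\ell(0)$. Spatial gradients, discrete or continuous, are denoted by $\nabla$, and gradients on $\Hy$ by $D$. Fix a point $o\in\Hy$.

\subsection{Equilibrium states and free energy.}
The Gibbs measure $\mm_N=Z_N^{-1}e^{-H}\prod_xd\sigma_x$ has infinite mass. We choose $Z_N$ so that its one-spin marginal is the volume measure. For a probability measure $P=f\mm_N$ put
\[
 S_N=\frac1N\E\log f,\qquad \omega^N_x=N^2D_x\log f,\qquad I_N=\E\Av|\omega^N_x|^2,\qquad A_N=\E\Av d(o,\sigma_x)^2 .
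\]
Given probability measures $(\mu_u)_{u\in\Hy}$ on $\Hy^{\Z^3}$, we say that a sequence $P_N$ \emph{has profile} $v:\T^3\to\Hy$ if
\[
 \Av\varphi(x/N)F(\theta_x\sigma)\longrightarrow\int_{\T^3}\varphi(x)\,\mu_{v(x)}(F)\,dx
\]
in probability, for every continuous $\varphi$ and every bounded continuous local $F$.

\begin{thm}\label{thm:static}
There are ergodic Gibbs measures $\mu_u$, with $g\mu_u=\mu_{gu}$ for every isometry $g$, and a constant $\rho\in(0,\infty)$, given by \eqref{eq:rho}, with the following property. If $P_N$ has a smooth profile $v$ and $A_N$ is bounded, then
\[
 \liminf_{N\to\infty}S_N\ge\cE(v):=\frac\rho2\int_{\T^3}|\nabla v|^2 .
\]
For every smooth $v$ there is such a sequence with $S_N\to\cE(v)$.
\end{thm}

We call a sequence as in the last sentence \emph{well prepared} for $v$.

\subsection{Convergence of the Langevin system to the harmonic map heat flow.}
A \emph{test function} is an element of $C_c^\infty(\Hy^\Lambda)$ for some finite $\Lambda\subset\Z^3$. For a local function $g$ put
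\[
 \hat g(u)=\mu_u(g),\qquad \partial g=\sum_xD_0(g\circ\theta_x).
\]
The mobility is
\begin{equation}\label{eq:kappa}
 \kappa=\inf\big\{\mu_o(|\partial g|^2):\ g\text{ a test function},\ |D\hat g(o)|=1\big\}.
\end{equation}

\begin{thm}\label{thm:main}
We have $0<\kappa<\infty$. Let $v$ be a smooth solution of \eqref{eq:flow}. Let $P^N_\tau$ be the law at time $N^2\tau$ of the diffusion \eqref{eq:L}. If $P^N_0$ is well prepared for $v(0)$, then $P^N_\tau$ is well prepared for $v(\tau)$ for every $\tau\ge0$. In particular it has profile $v(\tau)$.
\end{thm}

\begin{remark}
Consider the Metropolis--Hastings chain that proposes $\exp_{\sigma_x}(\ep\xi_x)$ at all sites, with standard Gaussian tangent vectors $\xi_x$. At fixed $N$, the expansion in \cite[Section 3]{GKMMN} gives the one-step generator $\frac{\ep^2}2\mathcal L+O(\ep^3)$ locally uniformly, so the chain converges in law to \eqref{eq:L}. If $\ep_N\to0$ fast enough, the chain started from $P_0^N$ therefore has profile $v(\tau)$ after $\lfloor2N^2\tau/\ep_N^2\rfloor$ steps.
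\end{remark}

\subsection{Closed forms.}
Let $\mathcal H_u$ be the Hilbert space of fields $\omega(\sigma)\in T_{\sigma_0}\Hy$ that are square integrable under $\mu_u$, and put $\omega_x=\omega\circ\theta_x$. We call $\omega$ \emph{closed} if, for each finite $\Lambda$ and almost every configuration outside $\Lambda$, the one-form $(\omega_x)_{x\in\Lambda}$ on $\Hy^\Lambda$ is closed as a distribution. The forms $\partial g$, with $g$ a test function, are called \emph{exact}.

\begin{thm}\label{thm:forms}
The closed forms in $\mathcal H_u$ are precisely the limits of exact forms.
\end{thm}

\section{Local equilibrium}\label{sec:local}

\subsection{Set-up.}
A \emph{chart} will mean a horospherical chart $(t,s)\in\R\times\R^m$, in which the metric is $dt^2+e^{2t}|ds|^2$. Any two charts differ by an isometry. The maps
\[
 a_{(w,r)}(t,s)=(t+w,\ r+e^{-w}s)
\]
form a simply transitive group of isometries. The quantities $1+d(o,\sigma)$ and $1+|t|+\log(1+|s|)$ are comparable.

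For Brownian motion on $\Hy$, the coordinate $t$ is a Brownian motion with drift $m/2$, and $s$ is conditionally Gaussian. Hence
\begin{equation}\label{eq:p}
 p(\sigma_x,\sigma_y)=Ce^{-m(t_x+t_y)/2}e^{-\beta(t_x-t_y)^2/2}\,
 \E\Big[c^{m/2}e^{-c|s_x-s_y|^2/2}\Big],\qquad c=\frac{\beta}{\int_0^1e^{-2t}},
\end{equation}
where the expectation is over a Brownian bridge $t$ from $t_x$ to $t_y$ with diffusivity $1/\beta$. Taking $s_x=s_y$ and differentiating, we see that $V(d)-\beta d^2/2$ has bounded first and second derivatives. Also $V'(0)=0$. Let $A=\operatorname{Hess}H+\operatorname{Ric}$ and $d_x=1+\sum_{y\sim x}d(\sigma_x,\sigma_y)$. It follows that
\begin{equation}\label{eq:hess}
 |D_xH|\le Cd_x,\qquad -C\le A_{xx}\le Cd_x,\qquad |A_{xy}|\le C\,\mathbf 1_{x\sim y}\quad(x\ne y).
\end{equation}

We use \eqref{eq:p} to add a path on every edge. Thus $t$ becomes a continuous function on the metric graph, and each edge $e$ has a conductance $c_e$. A law of the spins is extended by sampling the paths from their conditional law, which does not change $S_N$. For a function $\phi$ on the metric graph we write $\|\phi'\|_e^2=\int_e|\phi'|^2$ and $\|\phi'\|^2=\sum_e\|\phi'\|_e^2$.

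Given $t$, the gradient $\nabla s$ has the Gaussian law $\gamma_t\propto\exp(-\frac12\sum c_e|\nabla_es|^2)$. Under $\gamma_t$, each component of $\sum_ej_e\nabla_es$ has variance at most $\sum_ej_e^2/c_e$. We refer to this as Thomson's principle. Write $t=t^\circ+\bar t$ with $\bar t=\Av t_x$. By the matrix-tree theorem, for any site $x_0$,
\begin{equation}\label{eq:factor}
 \mm_N=\alpha_N\;\nu_N(dt^\circ)\;e^{m\bar t}d\bar t\;\gamma_t(d\nabla s)\;ds_{x_0}.
\end{equation}
Here $\nu_N$ is the Gaussian probability measure with weight $e^{-\beta\|t'\|^2/2}$, reweighted by $(\sum_T\prod_{e\notin T}c_e^{-1})^{-m/2}$, where $T$ runs over spanning trees. This factor is log-concave, since $\log c_e^{-1}$ is convex in $t$.

We call a probability measure \emph{strongly log-concave} if it has a log-concave density with respect to such a Gaussian measure, possibly with boundary conditions. We use three standard properties. Here $\|\cdot\|_*$ is the norm dual to $\|\phi'\|$.
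\begin{enumerate}
\item[(C1)] For a linear functional $l$, $\E e^{l-\E l}\le e^{\|l\|_*^2/2\beta}$.
\item[(C2)] A law with relative entropy $\Ent$ can be coupled to the measure so that the difference $\phi$ satisfies $\frac\beta2\E\|\phi'\|^2\le\Ent$. In particular, the $\lambda$-neighborhood of a set of probability at least $\frac12$ has probability at least $1-Ce^{-\lambda^2/C}$.
\item[(C3)] For a Lipschitz function $F$, $\E|F-\E F|\le C\,\E\|dF\|_*$.
\end{enumerate}
These follow from the Gaussian case by Caffarelli's contraction theorem \cite{Caf}; see \cite{FU} for transport on Wiener space. They also hold for $\gamma_t$, with its own Cameron--Martin norm.

For smooth $h$ on $\T^3$ with mean zero, put
\[
 \nu_N^h=\exp\big(N\Av h(x/N)t^\circ_x-N\Lambda_N(h)\big)\,\nu_N ,
\]
where $\Lambda_N(h)$ normalizes. Let $w_N^h$ be the mean of this measure at the vertices, interpolated linearly. We have $w_N^0=0$ by translation invariance. By (C1), applied to the tilted measures,
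\[
 \|(w_N^{h_1}-w_N^{h_2})'\|\le CN^{1/2}\|h_1-h_2\|_\infty .
\]
Comparing $h$ with its translates by one site gives a discrete $H^2$ bound on $w_N^h$, rescaled to $\T^3$. Thus \emph{the sequence $w_N^h$ is precompact in $H^1$ and in $C^0$}.

A \emph{background} is a field $t^0=t^h-w_N^h$ with $t^h\sim\nu_N^h$. It satisfies
\begin{equation}\label{eq:moments}
 \E\exp\big(\lambda\sup\nolimits_e|t^0|\big)\le Ce^{C\lambda^2}\qquad\text{for every edge }e\text{ and every }\lambda>0 .
\end{equation}
At the vertices this is (C1), because the Green function is bounded. Inside an edge, the deviation from linear interpolation is conditionally a Brownian bridge reweighted by $e^{-F}$, where $F$ is $m$-Lipschitz in the uniform norm. In particular $\alpha_N^{-1}=\nu_N(e^{-mt_0^\circ})$ lies in $[1,C]$.

For a law $P$, let $NS_N^t$ be the relative entropy of $t^\circ$ with respect to $\nu_N$. Let $NS_N^s$ be the mean relative entropy of $\nabla s$, given $t$, with respect to $\gamma_t$. Choose $x_0$ with $\E d(o,\sigma_{x_0})^2\le A_N$. In \eqref{eq:factor}, compare the two infinite factors with probability densities proportional to $e^{-|\bar t|}$ and $(1+|s_{x_0}|)^{-m-1}$. The chain rule for entropy gives
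\begin{equation}\label{eq:chain}
 S_N\ge S_N^t+S_N^s-C\big(1+\sqrt{A_N}\big)/N .
\end{equation}

\subsection{The infinite volume limit.}

\begin{lemma}\label{lem:nu}
There is an ergodic law $\nu$ of fields on the metric graph of $\Z^3$, invariant under lattice symmetries, such that every background satisfies
\[
 \Av\varphi(x/N)F(\theta_xt^0)\to\nu(F)\int\varphi
\]
in probability, for continuous $\varphi$ and bounded continuous local $F$.
\end{lemma}

\begin{proof}
Put $z_N=N^{-3}\log Z_N$. Bounding $p$ by its maximum off a spanning tree gives $z_N\le C$. Let $Q_k$ be $\mm_k$ conditioned on $(\Av t_x,\Av s_x)\in[0,1]^{m+1}$. By \eqref{eq:factor}, this event has mass of order one. By \eqref{eq:moments} and Thomson's principle, $d(o,\sigma_x)^2$ has bounded mean under $Q_k$.

Cover all but $O(kN^2)$ sites of $\T_N$ by cubes of side $k$. Put independent samples of $Q_k$ on the cubes, and independent uniform points of a unit ball on the other sites. Only the edges at the faces of the cubes change, and $|V|\le C(1+d^2)$. So the resulting law $Q$ satisfies
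\[
 N^{-2}S_N(Q)=z_N-z_k+O(1/k)+o(1)\qquad(N\to\infty).
\]
By \eqref{eq:chain}, $\liminf z_N\ge z_k-C/k$ for all $k$. Hence $z_N$ converges, and $N^{-2}S_N^t(Q)\to0$ as $N\to\infty$ and then $k\to\infty$.

By (C2), we can couple $t\sim Q$ with $t^0\sim\nu_N$ so that $N^{-3}\E\|(t-t^0)'\|^2$ vanishes in the same limit. The same holds for every background, since $\nu^h_N$ has entropy $O(N)$ relative to $\nu_N$. Away from the leftover sites, the field under $Q$ is periodic in law, has finite range of dependence, and does not depend on $N$.

Let $F$ be a bounded Lipschitz local function of the increments of $t^0$. Its averages, over macroscopic sets or over boxes of side much larger than $k$, are then close in $L^1$ to a constant depending only on $k$. The error vanishes as $k\to\infty$, so these constants converge. This proves the lemma, including ergodicity, for the increments. Finally, by (C1), the average of $t^0$ over $B_\ell(x)$ has mean square at most $C/\ell$. So $t^0$ is approximated, uniformly in $N$, by local functions of its increments.
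\end{proof}

Let $\mu$ be the following law. The field $t$ has law $\nu$. Given $t$, the components of $s$ are independent centered Gaussian fields whose covariance is the Green function $G_c$ of $\nabla^*c\nabla$. By \eqref{eq:moments} and Thomson's principle, $s_0$ has all moments and $\Av_{B_\ell}s\to0$. The law $\mu$ is ergodic, being a factor of the product of $\nu$ with a white noise. Put $\mu_u=a_u\mu$ for $u=(w,r)$.

\subsection{Splitting a configuration.}
A sequence $P_N$ is \emph{admissible} if $S_N$ and $A_N$ are bounded above. A \emph{splitting} of it is a representation
\[
 t=t^0+w_N,\qquad s=s^0+r_N
\]
on some probability space, with the following properties. The spins have law $P_N$, the field $t^0$ is a background, and $\nabla s^0$ has law $\gamma_t$ given $(t,t^0)$. Moreover,
\[
 \E\|w_N'\|^2+\E\sum_ec_e|\nabla_er_N|^2\le CN .
\]
We fix the additive constant by requiring that each component of $s^0$ have median zero over $\T_N$.

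For every $h$, two applications of (C2) give a splitting with
\begin{equation}\label{eq:optimal}
 \frac\beta{2N}\E\|(w_N-w_N^h)'\|^2\le S_N^t-\E\Av h\,t^\circ+\Lambda_N(h),\qquad
 \frac1{2N}\E\sum_ec_e|\nabla_er_N|^2\le S_N^s ,
\end{equation}
in which $(s,s^0)$ and $t^0$ are independent given $t$. We call it the \emph{optimal splitting} for $h$.

\begin{lemma}\label{lem:local}
For any splitting, the maps $u_N=(w_N,r_N)$, rescaled to $\T^3$, are tight for convergence in measure. For continuous $\varphi$ and bounded continuous local $F$,
\[
 \Av\varphi(x/N)\big[F(\theta_x(t,s))-\mu_{u_N(x)}(F)\big]\to0\quad\text{in probability}.
\]
\end{lemma}

\begin{proof}
The rescaled $w_N$ is bounded in $H^1$ in mean square. So it is tight in $L^2$, and is nearly constant on most boxes of fixed size.

\emph{The gradient of $s^0$.} Write $\sqrt c\,\nabla s^0=\mathsf P\xi$. Here $\xi$ is a white noise on the edges, independent of $(t,t^0)$, and $\mathsf P$ is the orthogonal projection onto $\{\sqrt c\,\nabla f\}$. Let $\mathsf P_x^k\le\mathsf P$ be the projection obtained from functions $f$ supported in $B_k(x)$. For an edge $e$ starting at $x$, replacing $\mathsf P$ by $\mathsf P_x^k$ makes a mean square error $m(\mathsf P-\mathsf P_x^k)(e,e)$.

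Tile the torus by boxes with sides between $k/2$ and $k$. Then $\mathsf P_x^k$ dominates the projection associated with the interior of the tile containing $x$. These projections have total rank at least $N^3(1-C/k)$, while $\mathsf P$ has rank $N^3-1$. So the average error is at most $C/k$.

Now $\mathsf P^k_x$ depends only on ratios of nearby conductances. Up to a vanishing error, $(\mathsf P_x^k\xi)_e$ is therefore a continuous local function of $\theta_x(t^0,\xi)$. Apply Lemma \ref{lem:nu} and let $k\to\infty$. On every macroscopic box, the empirical law of $(t^0,e^{w_N}\nabla s^0)$ converges to the law of $(t,\nabla s)$ under $\mu$.

\emph{Block averages of $s^0$.} Let $x_1,x_2$ be independent uniform sites. We claim that
\begin{equation}\label{eq:blocks}
 \Av_{B_\ell(x_1)}s^0-\Av_{B_\ell(x_2)}s^0\to0\quad\text{in probability, as }N\to\infty\text{ and then }\ell\to\infty .
\end{equation}
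Join a uniform point of each block to a common uniform site by discretized segments. This random path uses the edge $e$ on average $j_e\le C\sum_i(\ell+|e-x_i|)^{-2}$ times. Thus $\sum j_e^2\le C/\ell$, and averaging over $x_1,x_2$ gives
\[
 \E\sum_ej_e\|w_N'\|_e\le CN^{-2}\,\E\sum_e\|w_N'\|_e\le C .
\]
With probability at least $1-C/M$, therefore, $|w_N|\le M$ along at least half of the paths. Conditioning on these paths gives a unit flow between the blocks that is bounded by $2j$. By \eqref{eq:moments}, its energy with weights $1/c_e$ has mean at most $Ce^{2M}/\ell$ on this event.

The source and sink of this flow are at most $C\ell^{-3}$ at each site. They can be made uniform by flows inside the blocks, of energy at most $C\ell^{-1}\max c_e^{-1}$. This is at most $\ell^{-1/2}$ with high probability. Thomson's principle gives \eqref{eq:blocks}.

Since block averages of $s$ vanish under $\mu$, the two steps determine the empirical law of $s^0$ up to one global constant. Without that constant, the one-site law is a mixture of centered nondegenerate Gaussians. The normalization of the median therefore makes the constant vanish in the limit.

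\emph{Compactness.} At a uniform site, $s$ and $s^0$ are tight, and so is $r_N$. Let $c^0$ be the conductances of $t^0$. For $\zeta\in C_c^\infty(\Hy)$, considering separately the case $\|w_N'\|_e\ge1$, we get
\begin{equation}\label{eq:zeta}
 |\nabla_e\zeta(u_N)|\le C\|w_N'\|_e+C(c_e^0)^{-1/2}\sqrt{c_e}\,|\nabla_er_N| .
\end{equation}
So $\E\Av|N\nabla\zeta(u_N)|^{3/2}\le C$. This gives tightness of $u_N$, and shows that $r_N$ is nearly constant on most boxes of fixed size. The lemma follows.
\end{proof}

If $w_N$ is uniformly bounded, we may normalize $s^0$ to have mean zero instead. In that case its block averages are small by Thomson's principle directly.

\subsection{Symmetry.}
Let $P_N$ be $\mm_N$ conditioned on $|\Av t_x|,|\Av s_x|\le1/N$. It is admissible, and by Lemma \ref{lem:local} it converges locally to $\mu$. Resampling a fixed box moves these averages by $O(N^{-3})$ in probability, so it changes $P_N$ by $o(1)$ in total variation. Hence $\mu$ is a Gibbs measure, for the spins together with the paths.

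For an isometry $g$, the sequence $gP_N$ is also admissible. By Lemma \ref{lem:local}, its limit $g\mu$ is a mixture of the $\mu_u$. Being ergodic, it equals one of them. Thus every isometry is some $a_u$ composed with an element of the stabilizer of $\mu$.

This stabilizer is compact, so it fixes a point. The $a_u$ act freely, so it is the full stabilizer of that point. By the symmetry $s\mapsto-s$, the point has the form $(t_*,0)$.

From now on we subtract $t_*$ from all backgrounds and from the field with law $\nu$, and add it to $w_N$. Then $\mu_u$ is invariant under the stabilizer of $u$. Hence $g\mu_u=\mu_{gu}$, and the family is the same in every chart.

Every admissible sequence has a subsequence along which $u_N$ converges in law to a random map $u$. The law of $u$ is determined by the empirical measure of the spins. It therefore depends neither on the chart nor on the splitting. We call $u$ the \emph{limit profile}.

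Let $b_\ell(x)$ be the barycenter of the spins in $B_\ell(x)$, that is, the minimizer of the sum of squared distances. By ergodicity and symmetry, $d(b_\ell,u)\to0$ under $\mu_u$, and the law of this distance does not depend on $u$.

\section{Free energy and force}\label{sec:static}

\subsection{Homogenization.}
This subsection adapts standard arguments of stochastic homogenization; compare \cite{JKO,ZP}. Let $c_i$ be the conductance of the edge from $0$ to the unit vector $\mathbf e_i$. Let $L^2_c$ be the space of $g=(g_1,g_2,g_3)$ with $\|g\|_c^2=\sum_i\nu(c_ig_i^2)<\infty$. Let $L^2_{\rm pot}$ be the closure of the gradients $\nabla_i\psi=\psi\circ\theta_{\mathbf e_i}-\psi$ of bounded continuous local functions. Define
\begin{equation}\label{eq:rho}
 \rho=\min_{g\in L^2_{\rm pot}}\|\mathbf e_1+g\|_c^2 .
\end{equation}
By \eqref{eq:moments}, $0<\rho<\infty$. Let $g^i$ be the minimizer for $\mathbf e_i$. By lattice symmetry,
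\begin{equation}\label{eq:cell}
 \ip{\mathbf e_i+g^i}{q+g}_c=\rho\,q_i,\qquad \|q+g\|_c^2\ge\rho|q|^2\qquad(q\in\R^3,\ g\in L^2_{\rm pot}).
\end{equation}

Every curl-free $g\in L_c^2$ with mean zero belongs to $L^2_{\rm pot}$. Indeed, $g$ is integrable. By the ergodic theorem, its potential on $B_L$, centered by its average, is $o(L)$ in averaged $L^1$. Truncate the potential at $\pm\ep L$ and multiply it by a smooth bump $h_0(x/L)\ge0$. The gradient of the product differs from $h_0g$ by $O(\ep)+o(1)$ in the averaged $L^2_c$ norm. Now sum over translates and divide by $\sum_xh_0(x/L)$. This gives a bounded $\psi$ with $\|\nabla\psi-g\|_c=O(\ep)+o(1)$, and $\psi$ can be approximated boundedly by continuous local functions.

\begin{lemma}\label{lem:twoscale}
Consider a splitting with limit profile $u=(w,r)$. Then $\zeta(u)\in H^1$ almost surely for $\zeta\in C_c^\infty(\Hy)$, so $\nabla u$ is defined almost everywhere. Along a subsequence there is a random $g(x)\in(L^2_{\rm pot})^m$ such that, for bounded continuous $F$,
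\[
 \E\Av F\big(x/N,u_N(x),\theta_xt^0\big)\,N\sqrt c\,\nabla r_N\longrightarrow
 \E\int\nu\Big[F(x,u(x),\cdot)\,e^{w}\sqrt c\,(\nabla r+g)\Big]dx .
\]
For bounded continuous $f\ge0$ and random edge sets $\mathcal N_N$ whose density tends to zero in mean,
\begin{equation}\label{eq:lsc}
 \liminf\frac1N\E\sum_{e\notin\mathcal N_N}f(x/N,u_N)\,c_e|\nabla_er_N|^2\ge\rho\,\E\int f(x,u)\,e^{2w}|\nabla r|^2 .
\end{equation}
\end{lemma}

\begin{proof}
For a uniform site $x$, the law of $(u_N,x/N,u_N(x),\theta_xt^0)$ converges. In the limit the last entry has law $\nu$ and is independent of the others. We take weak limits of densities with respect to these laws.

The field $N\sqrt c\,\nabla r_N$ is bounded in $L^2$. By \eqref{eq:zeta}, $N\nabla\zeta(u_N)$ is bounded in $L^{3/2}$. Summation by parts shows that the limit of the latter is, for almost every $(u,x)$, curl-free with $\nu$-mean $\nabla\zeta(u)$.

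Choose $\zeta$ equal to the coordinate $s$ on a large ball. Where $u_N$ lies in a smaller ball, and outside a set of vanishing density,
\[
 N\sqrt c\,\nabla r_N=(1+o(1))\,e^{w_N}\sqrt{c^0}\,N\nabla\zeta(u_N).
\]
Both sides are uniformly integrable there. So the limit has the stated form, with $g$ curl-free, of mean zero and in $L^2_c$. Hence $g\in L^2_{\rm pot}$ componentwise.

Deleting $\mathcal N_N$ does not change the weak limit, so \eqref{eq:lsc} follows from lower semicontinuity and \eqref{eq:cell}. The case $f=1$, together with $w\in H^1$, gives $\zeta(u)\in H^1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:static}}
The idea is that symmetry forces $t$ to have the same stiffness as $s$. We claim that
\begin{equation}\label{eq:Lambda}
 \Lambda_N(h)\to\Lambda(h)=\max_w\int\Big(hw-\frac\rho2|\nabla w|^2\Big),
\end{equation}
and that $w_N^h$ converges to the maximizer with mean zero. The $\Lambda_N$ are locally Lipschitz in the uniform norm, uniformly in $N$. So it is enough to identify any subsequential limit $\Lambda$. For given $h$ we may also assume $w^h_N\to w^h$. Let $\Lambda^*\ge0$ be the Legendre transform of $\Lambda$.

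Suppose an admissible sequence has a deterministic limit profile, equal to $(w,r)$ in some chart. By \eqref{eq:chain}, the entropy inequality, \eqref{eq:optimal} and \eqref{eq:lsc},
\begin{equation}\label{eq:lower}
 \liminf S_N\ge\Lambda^*(w)+\frac\rho2\int e^{2w}|\nabla r|^2 .
\end{equation}

Conversely, let $r$ be smooth. Let $\psi^i$ be bounded continuous local functions with $\nabla\psi^i$ close to $g^i$. Take the background $t^0$ for $h$ and put
\[
 t=t^0+w_N^h,\qquad s_x=s^0_x+r(x/N)+\frac1N\sum_i\partial_ir(x/N)\,\psi^i(\theta_xt^0),
\]
where $\nabla s^0\sim\gamma_t$ and $\Av s^0=0$. Apply $a_u$ to the whole configuration, with $u$ uniform in $[0,1/N]^{m+1}$, so that the law has a density. By \eqref{eq:factor}, its entropy is
\[
 \Ent(\nu_N^h\,|\,\nu_N)+\frac12\E\sum c\,|\nabla(s-s^0)|^2+O(\log N).
\]
Forgetting the paths does not increase it, and $A_N$ is bounded. Use Lemmas \ref{lem:nu} and \ref{lem:local} and a diagonal argument. For every continuous $r\in H^1$ we obtain an admissible sequence with profile $(w^h,r)$ and
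\begin{equation}\label{eq:upper}
 \limsup S_N\le\int hw^h-\Lambda(h)+\frac\rho2\int e^{2w^h}|\nabla r|^2 .
\end{equation}

We apply \eqref{eq:lower} to these sequences in a second chart. It is obtained by inversion of the upper half-space, and its first coordinate satisfies $e^{\tilde t}=e^{-t}+e^t|s|^2$. The energy $\cE$ does not depend on the chart.

First take $h=0$. Given a smooth $\tilde w>0$, let $r=(\sqrt{e^{\tilde w}-1},0,\dots,0)$. The profile then has $\tilde t=\tilde w$, and comparing the two bounds gives $\Lambda^*(\tilde w)\le\frac\rho2\int|\nabla\tilde w|^2$. Additive constants play no role, so $\Lambda(h)$ is at least the maximum in \eqref{eq:Lambda}.

Next take any $h$, and let $r=\big((Me^{-w^h}-e^{-2w^h})^{1/2},0,\dots,0\big)$ with $M$ large. Now $\tilde t$ is constant on the profile, and comparing the two bounds gives
\[
 \Lambda(h)\le\int\Big(hw^h-\frac\rho2|\nabla w^h|^2\Big).
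\]
This proves the claim.

Now apply the entropy inequality to the maximum of finitely many of the functions $N(\Av h\,t^\circ-\Lambda_N(h))$, and use \eqref{eq:lsc} once more. For every admissible sequence with a possibly random limit profile $(w,r)$, we get
\begin{equation}\label{eq:both}
 \liminf S_N^t\ge\frac\rho2\E\int|\nabla w|^2,\qquad \liminf S_N^s\ge\frac\rho2\E\int e^{2w}|\nabla r|^2 .
\end{equation}
With \eqref{eq:chain}, this gives $\liminf S_N\ge\E\,\cE(u)$. For a smooth profile $(w,r)$, equality is attained by \eqref{eq:upper} with $h=-\rho\Delta w$, after an isometry that makes $\int w=0$. \qed

\subsection{The force.}
Fix a smooth map $v$. Use one chart to identify $\Hy$ with $\R^{m+1}$, and put $y=u-v$. We measure the distance from $u$ to $v$ by
\[
 \cD(u)=\int_{|y|\le1}\big(|\nabla y|^2+|y|^2\big)+\int_{|y|>1}\big(1+|\nabla u|^2\big),
\]
where $|\nabla u|$ is the hyperbolic norm.

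Now let $(t,s)$ be any chart, let $s^a$ be a component of $s$, and let $\varphi$ be smooth on $\T^3$. Put $w_v=t\circ v$. Fix a smooth $\chi:\R\to[0,1]$ that equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. For $u=(w,r)$ define
\begin{equation}\label{eq:X}
\begin{gathered}
 X(x,u)=\varphi\,\chi(w-w_v)\,\partial_{s^a},\qquad
 \cJ(u)=\rho\int\chi(w-w_v)\,e^{2w}\,\nabla\varphi\cdot\nabla r^a,\\
 X_\ell(x)=\varphi(x/N)\,\chi\big(t(b_\ell(x))-w_v(x/N)\big)\min(1,\ell e^{-t_x})\,\partial_{s^a}\in T_{\sigma_x}\Hy .
\end{gathered}
\end{equation}
For smooth $u$ uniformly close to $v$, $\cJ(u)$ is the derivative of $\cE$ at $u$ in the direction $X$.

The field $X_\ell$ is bounded and local. Under $\mu_u$ it converges in $L^2$, as $\ell\to\infty$, to the Killing field $\varphi\chi(w-w_v)\partial_{s^a}$ evaluated at $\sigma_x$. The convergence is uniform in $u$, because $|X_\ell|\le Ce^{d(\sigma_x,b_\ell)}$ and this bound has uniformly bounded moments.

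\begin{proposition}\label{prop:force}
There are $C$ and $\ep_\ell\downarrow0$, depending only on bounds for $v$ and $\varphi$, with the following property. Let $P_N$ be admissible with limit profile $u$, with $I_N<\infty$ and $S_N\to S$. Put $\Upsilon=S-\E\,\cE(u)+\E\,\cD(u)$. Then
\[
 \limsup_{N\to\infty}\Big(\big|\E\Av\ip{X_\ell}{\omega^N}-\E\cJ(u)\big|-\ep_\ell(1+I_N)\Big)\le C\,\Upsilon .
\]
\end{proposition}

The error is $\Upsilon$ rather than $\sqrt\Upsilon$, which is what Gr\"onwall's inequality will need. The proof uses the following cutoff, constructed in Appendix \ref{app:cutoff}.

\begin{lemma}\label{lem:cutoff}
For a splitting, put $\tilde w=w_N-w_v(\cdot/N)$. There is a function $\chi_N:\T_N\to[0,1]$, depending only on $(t,t^0)$, such that:
\begin{enumerate}
\item[(i)] $\chi_N-\chi(\tilde w)\to0$ in measure. Outside a set of vanishing density, $\nabla\chi_N=0$ where $|\tilde w|<\frac12$.
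\item[(ii)] $\sum_ec_e|\nabla_e\chi_N|^2\le C\|\tilde w'\|^2$.
\item[(iii)] The sum of $\exp(4\sup_et)$ over the edges touching the support of $\chi_N$ has mean $O(N^3)$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:force}]
Use the optimal splitting for $h=-\rho\Delta w_v$. We may assume that $S^t_N$ and $S^s_N$ converge. By \eqref{eq:chain}, the gap in each inequality of \eqref{eq:both} is at most $S-\E\,\cE(u)$. By \eqref{eq:Lambda}, the right side of the first bound in \eqref{eq:optimal} tends to the first gap plus $\frac\rho2\E\int|\nabla(w-w_v)|^2$. Also $\nabla w_N^h\to\nabla w_v$ strongly after rescaling. Together with (ii), this gives the first of the bounds
\begin{equation}\label{eq:two}
 \limsup\frac1N\E\sum c\,|\nabla\chi_N|^2\le C\Upsilon,\qquad
 \limsup\frac1N\E\sum_{\nabla\chi_N\ne0}c\,|\nabla r_N|^2\le C\Upsilon .
\end{equation}
For the second, use (i), \eqref{eq:lsc} and \eqref{eq:optimal}. They bound the left side by twice the second gap plus $\rho\,\E\int_{|w-w_v|\ge1/2}e^{2w}|\nabla r|^2$. The last term is at most $C\,\E\cD(u)$.

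Choose $\psi^i$ with $\|\nabla\psi^i-g^i\|_c\le\delta$, and put $\varphi_N=\varphi+N^{-1}\sum_i\partial_i\varphi\,\psi^i(\theta_xt^0)$. Given $(t,t^0)$, the density of $s$ is proportional to $f\exp(-\frac12\sum c|\nabla s|^2)$, and $\nabla s^0$ has mean zero. Integration by parts in $s$ gives
\begin{equation}\label{eq:ibp}
 \E\Av\ip{\chi_N\varphi_N\,\partial_{s^a}}{\omega^N}
 =\frac1N\E\sum c\,\nabla(\chi_N\varphi_N)\,\nabla s^a
 =\frac1N\E\sum c\,\nabla(\chi_N\varphi_N)\,\nabla r_N^a .
\end{equation}
Expand the gradient of the product. The term containing $\nabla\chi_N$ is at most $C\Upsilon+o(1)$ in absolute value, by \eqref{eq:two} and the Cauchy--Schwarz inequality.

In the other term, the factor multiplying $N\sqrt c\,\nabla r_N^a$ is bounded in $L^4$ by (iii). Also $N\nabla\varphi_N=\sum_i\partial_i\varphi\,(\mathbf e_i+\nabla\psi^i)+O(1/N)$. By Lemma \ref{lem:twoscale} and \eqref{eq:cell}, this term tends to $\E\cJ(u)+O(\delta)$.

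Finally, use (i), (iii), Lemma \ref{lem:local} and the convergence of $X_\ell$ noted above. They give
\[
 \limsup_N\E\Av|X_\ell-\chi_N\varphi_N\partial_{s^a}|^2\le\ep_\ell^2
\]
for some $\ep_\ell\downarrow0$ independent of $\delta$. So the left side of \eqref{eq:ibp} differs from $\E\Av\ip{X_\ell}{\omega^N}$ by at most $\ep_\ell(1+I_N)$ for large $N$. Let $\delta\to0$.
\end{proof}

\section{Closed forms}\label{sec:forms}

By symmetry it is enough to consider $\mu=\mu_o$, in a chart centered at $o$. In this section $\E$ is the expectation under $\mu$.

\subsection{Forms orthogonal to the exact forms.}

\begin{proposition}\label{prop:harmonic}
Let $\omega$ be closed and orthogonal to the exact forms, and let $h:\Z^3\to\R$ have finite support. Then
\begin{equation}\label{eq:harmonic}
 \Big|\E\sum_xh_x\ip{\omega_x}{D_xF}\Big|\le C\,\|\nabla h\|_{\ell^2}\,\|\omega\|\,\|F\|_{L^2}
\end{equation}
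for every bounded $F$ with square integrable weak derivatives in the spins of $\operatorname{supp}h$. The function $F$ may depend measurably on the other spins, and on the paths of the edges not touching $\operatorname{supp}h$.
\end{proposition}

\begin{proof}
A \emph{test field} is a smooth vector field $Y=(Y_x)$ with compact support on some $\Hy^\Lambda$, such that $Y_x=0$ unless $x$ and its neighbors lie in $\Lambda$. Let $d^*$ be the adjoint of the exterior derivative with respect to $\mu$. The Weitzenb\"ock formula reads
\begin{equation}\label{eq:W}
 \E|d^*Y|^2+\E|dY|^2=Q(Y,Y):=\E\sum_{x,y}\Big(|D_yY_x|^2+\ip{Y_x}{A_{xy}Y_y}\Big).
\end{equation}
The hypotheses say that $(\omega_x)$ annihilates both $dd^*Y$ and $d^*dY$. Hence, for $Y$ with a single component at $x$,
\begin{equation}\label{eq:weak}
 \E\ip{\omega_x}{D^*DY_x}+\sum_y\E\ip{\omega_y}{A_{yx}Y_x}=0 .
\end{equation}

We first prove that $\omega$ is regular. Let $\mathsf H^1$ be the closure of the test functions in the norm $(\E\phi^2+\E\sum_y|D_y\phi|^2)^{1/2}$. Put
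\[
 \varrho=\sum_ye^{-|y|}\log\cosh d(o,\sigma_y),\qquad \eta_k=\chi(\varrho/k).
\]
By \eqref{eq:hess}, $|D\varrho|\le C$ and $|\mathcal L\varrho|\le C(1+\varrho)$. Thus $|D\eta_k|\le C/k$, the function $\mathcal L\eta_k$ is bounded, and $d_x$ is bounded on the support of $\eta_k$.

Let $\mathbf n$ be one of the unit fields $\partial_t$, $e^{-t}\partial_{s^a}$. These have bounded covariant derivatives. For a test function $\phi$ we may insert $Y_x=\eta_k\phi\,\mathbf n(\sigma_x)$ in \eqref{eq:weak}, by approximating $\varrho$ with finite sums. All terms except the one containing $\mathcal L\phi$ are controlled by $\phi$ and $D\phi$, so
\[
 \big|\E\,\eta_k\ip{\omega_x}{\mathbf n}\,(\lambda-\mathcal L)\phi\big|\le C_{k,x,\lambda}\,\|\omega\|\,\|\phi\|_{\mathsf H^1}.
\]
By the Riesz theorem, some element of $\mathsf H^1$ has the same pairing with every $(\lambda-\mathcal L)\phi$. For large $\lambda$ these functions are dense in $L^2$, by Lemma \ref{lem:dense}. Therefore $\eta_k\ip{\omega_x}{\mathbf n}\in\mathsf H^1$ for all $k$.

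Put $f_x=\eta_kh_x$. By approximation in $\mathsf H^1$, \eqref{eq:weak} gives $Q(\omega,f^2\omega)=0$. Subtracting this from $Q(f\omega,f\omega)$ leaves
\[
 Q(f\omega,f\omega)=\E\sum_xh_x^2|D\eta_k|^2|\omega_x|^2-\frac12\E\sum_{x\ne y}\eta_k^2(h_x-h_y)^2\ip{\omega_x}{A_{xy}\omega_y}.
\]
By \eqref{eq:hess}, this is at most $C\|\nabla h\|^2\|\omega\|^2+o(1)$ as $k\to\infty$. By \eqref{eq:W} and the same approximation, $\E|d^*(f\omega)|^2\le Q(f\omega,f\omega)$. This proves \eqref{eq:harmonic} for test functions $F$.

It follows that $d^*(h\omega)$ is represented by a function in $L^2(\mu)$ with the stated bound. The representation holds for the conditional Gibbs measure on $\operatorname{supp}h$, for almost every outside configuration. Smooth compactly supported functions are dense in the Sobolev space of a complete weighted manifold. Hence the bound extends to the stated class of $F$.
\end{proof}

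\subsection{Concentration of potentials.}
Let $\omega$ be closed and let $\Lambda=B_{30L}$. Since $\Hy^\Lambda$ is simply connected, there is a function $\Psi$ with $D_x\Psi=\omega_x$ for $x\in\Lambda$. We regard a Killing field of $\Hy$ as an element of $\mathcal H_o$ by evaluating it at $\sigma_0$.

\begin{proposition}\label{prop:potential}
Suppose $\omega$ is closed and orthogonal to the Killing fields $\partial_{s^a}$ and $\partial_t-s\cdot\partial_s$. Let $\cG$ be generated by $s$ outside $\Lambda$ and by $t$ on the edges not touching $B_L$. There are $p_0>0$ and $\cG$-measurable variables $\Psi_L$ such that, for every $\ep>0$,
\[
 \liminf_{L\to\infty}\mu\big(|\Psi-\Psi_L|<\ep L^{5/2}\big)\ge p_0 .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: a log-concave part of the conditional law.} Let $K=\nabla^*c\nabla$ on $\Lambda$ with zero boundary values. Let $\mathsf E(f)=\sum c|\nabla f|^2$, summed over the edges touching $\Lambda$. Given $t$ and $\cG$, we have $s=s^{\rm h}+s^{\rm g}$ on $\Lambda$. Here $s^{\rm h}$ is the harmonic extension of the boundary values, and $s^{\rm g}$ is centered Gaussian with covariance $K^{-1}$.

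As in \eqref{eq:factor}, the law of $t$ given $\cG$ is a strongly log-concave measure times $e^{-\mathsf E(s^{\rm h})/2}$. The last factor need not be log-concave, and we remove it as follows.

Let $\psi$ minimize $\mathsf E$ among the functions that have the same boundary values and vanish on $B_{L+1}$. Then $\psi$, $\mathsf E(\psi)$ and $f=\mathbf 1_\Lambda\nabla^*c\nabla\psi$ are $\cG$-measurable. For $y=s^{\rm h}-\psi$ we have
\[
 \mathsf E(y)=\mathsf E(\psi)-\mathsf E(s^{\rm h})=\ip f{K^{-1}f}.
\]
Thus multiplying $\mu$ by $e^{-\mathsf E(y)/2}\le1$ removes the unwanted factor.

We show that $\mathsf E(y)$ is tight. Let $\eta$ equal $1$ on $B_{L+1}$ and $0$ outside $B_{3L}$, with $|\nabla\eta|\le C/L$. Compare $\psi$ with $(1-\eta)s^{\rm h}$. Harmonicity gives
\[
 \mathsf E(y)\le\mathsf E(\eta s^{\rm h})=\sum_{e=\{x,x'\}}c_e|\nabla_e\eta|^2\,s^{\rm h}_x\cdot s^{\rm h}_{x'} .
\]
Given $t$, the components of $s^{\rm h}$ are centered with covariance $\Gamma=G_c-K^{-1}$. This is positive and harmonic on $\Lambda$ in each variable.

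We use the Harnack inequality of \cite[Theorem 1.3]{ADS}. It states that a positive harmonic function on a graph ball of radius $n$ satisfies $\max\le C_{\rm H}\min$ on the ball of radius $n/2$. In dimension three, $C_{\rm H}$ is bounded in terms of the averages of $c^4$ and $c^{-4}$ over the larger ball. With $n=24L$, the constant $C_{\rm H}$ is tight, and
\[
 \max_{B_{4L}\times B_{4L}}\Gamma\le C\,C_{\rm H}^2\,L^{-6}\ip{\mathbf 1_{B_{4L}}}{G_c\mathbf 1_{B_{4L}}} .
\]
By Thomson's principle, the last pairing has mean $O(L^5)$. So $\E[\mathsf E(y)\,|\,t]$ is of order $L^{-2}L^3L^{-1}=1$ in probability, and $\mathsf E(y)$ is tight.

Let $\mathcal A$ be the event that $|t|\le(\log L)^{2/3}$ on the edges touching $\Lambda$, and that $\ip f{(-\Delta_\Lambda)^{-1}f}\le\exp((\log L)^{3/4})$. Its probability tends to one. Put
\[
 \tilde\mu=\mathbf 1_{\mathcal A}\,e^{-\mathsf E(y)/2}\mu\le\mu .
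\]
The mass of $\tilde\mu$ is at least some $p_0>0$ for large $L$. The first condition in $\mathcal A$ is convex, and the second is $\cG$-measurable. So under $\tilde\mu$ the law of $t$ given $\cG$ is strongly log-concave. The law of $s$ given $t$ and $\cG$ is unchanged. On $\mathcal A$, the quantities $c_e$, $c_e^{-1}$ and $\mathsf E(y)$ are at most $L^{o(1)}$.

\emph{Step 2: moving the Gaussian field with $t$.} Vary $t$ in a direction $\phi$ supported on the edges touching $B_L$, with $\|\phi'\|=1$. For $e=\{x,x'\}$ the conductance changes at the rate
\[
 \dot c_e=c_e(\phi_x+\phi_{x'}+\epsilon_e),\qquad|\epsilon_e|\le\|\phi'\|_e .
\]
The resulting change in the mean and covariance of $s$ is produced by the velocity
\[
 Y=-\tfrac12K^{-1}\nabla^*(\dot c\,\nabla z),\qquad z=s^{\rm g}+2y .
\]
Here we used that $s^{\rm h}=y$ on $B_{L+1}$, where also $z=s+y$. We claim that on $\mathcal A$ this velocity is close to a local dilation:
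\begin{equation}\label{eq:dilation}
 \E\big[\|Y+\phi s\|_{\ell^2}^2\,\big|\,t,\cG\big]\le L^{5/3+o(1)} .
\end{equation}
The identity $(\phi_x+\phi_{x'})\nabla z=2\nabla(\phi z)-(z_x+z_{x'})\nabla\phi$ gives
\[
 Y+\phi s=-\phi y+K^{-1}\nabla^*\big(c\,(\alpha_ez_x+\alpha'_ez_{x'})\big),\qquad\sum_e(\alpha_e^2+\alpha_e'^2)\le C .
\]
By the Sobolev inequality, $\|\phi y\|_2\le\|\phi\|_6\|y\|_3\le L^{1/2+o(1)}$.

The second moment matrix of each component of $z$ is at most $(1+4\mathsf E(y))K^{-1}$. Put $W=c\nabla K^{-2}\nabla^*c$. It is therefore enough to bound the norm of the entrywise product of $W(e,\tilde e)$ and $K^{-1}(x,\tilde x)$, where $x,\tilde x$ are chosen endpoints of $e,\tilde e$.

The Nash inequality gives $e^{-K/\lambda}(x,x)\le L^{o(1)}\lambda^{3/2}$. So the spectral measure of $K$ at any site gives mass at most $L^{o(1)}\lambda^{3/2}$ to $[0,\lambda]$. Since $K\ge L^{-2-o(1)}$, we obtain
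\[
 \|W\|\le L^{2+o(1)},\qquad W(e,e)\le L^{o(1)}\max_xK^{-2}(x,x)\le L^{1+o(1)} .
\]
Split $K^{-1}$ spectrally at $K=L^{-2/3}$. One part has norm at most $L^{2/3}$. The other has diagonal entries at most $L^{-1/3+o(1)}$. For two nonnegative definite matrices, Schur's inequality bounds the norm of the entrywise product by the norm of one times the largest diagonal entry of the other. Each part thus contributes $L^{5/3+o(1)}$, which proves \eqref{eq:dilation}.

\emph{Step 3: a Poincar\'e inequality.} Put $g^{(1)}_x=\partial_{s_x}\Psi$ and $g^{(2)}_x=(\partial_{t_x}-s_x\cdot\partial_{s_x})\Psi$. Define the flows $j^{(i)}=\nabla(-\Delta)^{-1}(\mathbf 1_\Lambda g^{(i)})$, using the Laplacian of $\Z^3$. Their norms are taken over the edges touching $\Lambda$.

Apply (C3) to $s$ given $t$ and $\cG$, using $\ip{g^{(1)}}{K^{-1}g^{(1)}}\le\sum|j^{(1)}|^2/c$. Then apply (C3) to the conditional mean of $\Psi$ as a function of $t$. By Step 2, its derivative in the direction $\phi$ is the conditional mean of
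\[
 \ip\phi{g^{(2)}}+\ip{Y+\phi s}{g^{(1)}} .
\]
Let $\Psi_L$ be a median of $\Psi$ under $\tilde\mu$ given $\cG$. Since $\tilde\mu\le\mu$, we obtain
\begin{equation}\label{eq:poincare}
 \int|\Psi-\Psi_L|\,d\tilde\mu\le C\,\E\|c^{-1/2}j^{(1)}\|_2+C\,\E\|j^{(2)}\|_2+L^{5/6+o(1)}\Big(\E\sum_{x\in\Lambda}|\omega_x|^2\Big)^{1/2}.
\end{equation}
This argument applies directly when $\Psi$ is smooth with compact support in the spins of $\Lambda$. For fixed $L$, the right side is continuous in the $L^2$ norm of the gradient. The general case follows by truncating $\Psi$ and approximating in the Sobolev space of the conditional Gibbs measure on $\Lambda$.

The last term in \eqref{eq:poincare} is $L^{7/3+o(1)}$. For the other two, note that $g^{(1)}$ and $g^{(2)}$ are stationary fields in $L^{12/7}(\mu)$. They have mean zero by hypothesis. The kernel of $\nabla(-\Delta)^{-1}$ is $O((1+|x|)^{-2})$, so Young's inequality gives
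\[
 \|j\|_3\le CL^{1/4}\|\mathbf 1_\Lambda g\|_{12/7}.
\]
Hence $L^{-2}\|j\|_3$ is bounded in $L^{12/7}(\mu)$ by $C\|g\|_{L^{12/7}}$. If $g$ is a lattice derivative of a bounded stationary field, summation by parts gives $|j|\le C\log L$. By ergodicity, such $g$ span a dense subspace of the fields with mean zero. So $\|j^{(i)}\|_3=o(L^2)$ in $L^{12/7}(\mu)$.

By H\"older's inequality and \eqref{eq:moments}, the right side of \eqref{eq:poincare} is $o(L^{5/2})$. Markov's inequality finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:forms}}
Limits of exact forms are closed. It remains to show that a closed $\omega$ orthogonal to the exact forms vanishes.

The forms $\partial t_0$ and $\partial s_0^a$ are limits of exact forms. They are dual to the Killing fields of Proposition \ref{prop:potential}, because $\E s_0=0$. Subtract a combination of them from $\omega$ to get a form $\tilde\omega$ to which that proposition applies. Then $\ip\omega{\tilde\omega}=\|\omega\|^2$.

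Let $\Psi$ be the potential of $\tilde\omega$, and let $F$ be $\Psi-\Psi_L$ truncated at $\pm\ep L^{5/2}$. Let $h_x=h_0(x/L)$, where $h_0\ge0$ is smooth, is supported in $(-1,1)^3$ and has integral one. Then $\|\nabla h\|_{\ell^2}\le CL^{1/2}$, and Proposition \ref{prop:harmonic} gives
\[
 \E\Big[\mathbf 1_{|\Psi-\Psi_L|<\ep L^{5/2}}\;L^{-3}\sum_xh_x\ip{\omega_x}{\tilde\omega_x}\Big]\le C\ep\|\omega\| .
\]
By the ergodic theorem, the normalized sum tends to $\|\omega\|^2$ in $L^1$. Hence $p_0\|\omega\|^2\le C\ep\|\omega\|$ for every $\ep>0$, and $\omega=0$. \qed

\begin{corollary}\label{cor:mobility}
We have $0<\kappa<\infty$. Let $\omega\in\mathcal H_u$ be closed, and let $U\in T_u\Hy$ satisfy $\ip\omega{\partial g}=\ip U{D\hat g(u)}$ for all test functions $g$. Then, for every Killing field $R$,
\[
 \|\omega\|^2=\kappa^{-1}|U|^2,\qquad\ip\omega R=\kappa^{-1}\ip U{R(u)} .
\]
\end{corollary}

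\begin{proof}
Equivariance gives $\ip{\partial g}R=\ip{D\hat g(u)}{R(u)}$. So $\mathsf M:\partial g\mapsto D\hat g(u)$ extends to a bounded map on the closed forms. It is onto, as $\partial t_0$ and $\partial s_0^a$ show.

The symmetric map $\mathsf M\mathsf M^*$ commutes with the stabilizer of $u$, so it is a positive scalar. By \eqref{eq:kappa}, this scalar is $\kappa^{-1}$. By Theorem \ref{thm:forms}, the hypothesis says that $\omega=\mathsf M^*U$. Both formulas follow.
\end{proof}

\section{From the Langevin system to the deterministic PDE}\label{sec:PDE}

Fix $T>0$. By \eqref{eq:hess}, the generator has Bakry--\'Emery curvature bounded below. Its semigroup is therefore the Wasserstein gradient flow of the entropy \cite{AGS}. In particular,
\begin{equation}\label{eq:dissipation}
 S_N(\tau)+\int_0^\tau I_N=S_N(0),\qquad\sqrt{A_N(\tau)}\le\sqrt{A_N(0)}+\int_0^\tau\sqrt{I_N}.
\end{equation}
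For smooth bounded $F$ with bounded gradient we also have
\begin{equation}\label{eq:continuity}
 \frac d{d\tau}\E F=-\E\sum_x\ip{D_xF}{\omega_x^N}.
\end{equation}
By \eqref{eq:chain} and \eqref{eq:dissipation}, the quantities $S_N(\tau)$, $A_N(\tau)$ and $\int_0^TI_N$ are bounded, uniformly in $N$ and $\tau\le T$.

\subsection{The limiting velocity.}
Give $\tau\in[0,T]$ Lebesgue measure, and let $x$ be a uniform site. The distributions of $(\tau,x/N,\theta_x\sigma(N^2\tau))$ are tight. Let $\Pi$ be a limit along a subsequence.

For each $\tau$, Lemma \ref{lem:local} allows us to replace $F(\theta_x\sigma)$ by $\mu_{b_\ell(x)}(F)$ in averages, as $N\to\infty$ and then $\ell\to\infty$. Hence, under $\Pi$, the limit $u=\lim b_\ell$ exists, and $\sigma$ has law $\mu_u$ given $(\tau,x,u)$.

Along a further subsequence, $\omega^N$ has a weak limit $\omega\in L^2(\Pi)$. That is, for bounded continuous local fields $Y$,
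\begin{equation}\label{eq:weaklimit}
 \int_0^T\E\Av\ip Y{\omega^N}\,d\tau\to\Pi\ip Y\omega,\qquad\Pi|\omega|^2\le\liminf\int_0^TI_N .
\end{equation}

We also need the derivative of the barycenter. On $\Hy$, the Hessian of $\frac12d^2$ in one variable is at least the identity, and its mixed derivative has norm at most one. So $|D_0b_\ell|\le|B_\ell|^{-1}$. By the implicit function theorem and ergodicity, $|B_\ell|D_0b_\ell$ converges in $\mu_u$-probability to a linear map $J=J(u,\sigma_0):T_{\sigma_0}\Hy\to T_u\Hy$. Consequently, for $\zeta\in C_c^\infty(\Hy)$,
\begin{equation}\label{eq:J}
 \partial\big(\zeta(b_\ell)\big)\to J^*D\zeta(u)\quad\text{boundedly, in $\mu_u$-probability}.
\end{equation}
Define $U(\tau,x,u)=\mu_u(J\omega)$.

\begin{lemma}\label{lem:velocity}
For $\Pi$-almost every $(\tau,x,u)$, the pair $\omega,U$ satisfies the hypotheses of Corollary \ref{cor:mobility}.
\end{lemma}

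\begin{proof}
Let $\alpha$ be a smooth two-form with compact support on $\Hy^\Lambda$, with components only at sites whose neighbors lie in $\Lambda$. Let $\zeta_\ell$ be $\zeta\in C_c^\infty(\Hy)$ evaluated at the barycenter of the spins in $B_\ell\setminus\Lambda$. Then $\zeta_\ell\,d^*\alpha=d^*(\zeta_\ell\alpha)$ is bounded and divergence-free for $\mm_N$. So it pairs to zero with $\omega^N$, as do its translates.

Average this identity against a smooth $\varphi(\tau,x/N)$. Let $N\to\infty$ and then $\ell\to\infty$. Using countably many $\alpha$, $\zeta$ and $\varphi$, we find that $\omega$ is closed for almost every $(\tau,x,u)$.

Next let $g$ be a test function, and put
\[
 g_\ell=\zeta(b_\ell)\big(\Av_{y\in B_\ell}g\circ\theta_y-\hat g(b_\ell)\big).
\]
Apply \eqref{eq:continuity} to $\Av\varphi(\tau,x/N)\,g_\ell\circ\theta_x$, with $\varphi$ vanishing at times $0$ and $T$. In the limit,
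\[
 \Pi(\partial_\tau\varphi\;g_\ell)=\Pi\big(\varphi\ip\omega{\partial g_\ell}\big).
\]
As $\ell\to\infty$, we have $g_\ell\to0$ and $\partial g_\ell\to\zeta(u)(\partial g-J^*D\hat g(u))$, boundedly and in probability. Hence $\ip\omega{\partial g}=\ip U{D\hat g(u)}$.
\end{proof}

\subsection{The relative free energy.}
We use the identification $\Hy=\R^{m+1}$ from the definition of $\cD$, with $y=u-v$. Fix a smooth compactly supported map $\pi$ of $\R^{m+1}$ that is the identity on the unit ball.

Let $\mathcal F(u)=\int\mathsf f(x,u,\nabla u)$. Assume that $\mathsf f$ is smooth, is a polynomial of degree at most two in $\nabla u$, and is bounded by $C(1+|\nabla u|^2)$. Let $\mathcal F'(v)$ be its Euler--Lagrange expression. Then
\begin{equation}\label{eq:taylor}
 \mathcal F(u)=\mathcal F(v)+\int\mathcal F'(v)\cdot\pi(y)+O(\cD(u)).
\end{equation}
Indeed, the linear term equals $\int(\partial_u\mathsf f\cdot\pi(y)+\partial_{\nabla u}\mathsf f\cdot\nabla\pi(y))$, with the derivatives taken at $v$. The remainder is then bounded pointwise, by Taylor's formula on $\{|y|\le1\}$ and by the growth bound elsewhere. For $\mathcal F=\cE$, the remainder is at least $C^{-1}|\nabla y|^2-C|y|^2$ on the first set, and at least $C^{-1}|\nabla u|^2-C$ on the second.

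Let $\vartheta(y)$ be smooth, equal to $|y|^2$ on the unit ball, at least $1$ outside it, and constant for $|y|\ge2$. With $v=v(\tau)$, put
\[
 \Theta(\tau,x,u)=-\cE(v)-\cE'(v)\cdot\pi(y)+C_0\,\vartheta(y),\qquad\mathcal P(\tau,u)=\cE(u)+\int\Theta .
\]
For large $C_0$ we have $\mathcal P\ge\cD/C$. Also $\mathcal P$ and its first variation vanish at $u=v$.

The $L^2$ gradient of $\cE$ at $v$ is $-\rho\mathcal T(v)$. Take three charts with distinct points at infinity. At every point of $\Hy$, their fields $\partial_{s^a}$ together span the tangent space, since three distinct unit normals cannot all be parallel. So there is a sum $X$ of fields of the form \eqref{eq:X}, smooth in $\tau$, such that
\begin{equation}\label{eq:choice}
 X=-\rho\mathcal T(v)=-D\Theta=-\kappa^{-1}\partial_\tau v\qquad\text{at }u=v .
\end{equation}
Let $X_\ell$ and $\cJ$ be the corresponding sums. Define the smooth bounded function
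\[
 q=\frac\kappa4|X-D\Theta|^2+\partial_\tau\Theta .
\]

\begin{lemma}\label{lem:Q}
For $\tau\le T$ and every map $u$ of finite energy, $\big|\int q-\kappa\cJ(u)\big|\le C\,\cD(u)$.
\end{lemma}

\begin{proof}
By \eqref{eq:taylor}, it is enough to show that the left side is $O(\ep^2)$ for $u=v+\ep\phi$ with $\phi$ smooth. By \eqref{eq:choice}, $\frac14|X-D\Theta|^2=-\ip X{D\Theta}+O(\ep^2)$. Also $\cJ(u)=\cE'(u)[X]$. Thus
\[
 \int q-\kappa\cJ(u)=\partial_\tau\mathcal P(\tau,u)-\kappa\,\mathcal P'(u)[X]+O(\ep^2)
 =\partial_\tau\mathcal P(\tau,u)+\mathcal P'(u)[\partial_\tau v]+O(\ep^2),
\]
where we used $\mathcal P'(u)=O(\ep)$ and \eqref{eq:choice}. The two main terms add up to $\frac d{d\tau}\mathcal P(\tau,v(\tau)+\ep\phi)$, which is $O(\ep^2)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
For fixed $\tau$, consider the subsequences along which $S_N(\tau)\to S$ and $P^N_\tau$ has a limit profile $u$. Let $\mathcal R(\tau)$ be the supremum over them of
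\begin{equation}\label{eq:R}
 S+\E\int\Theta(\tau,x,u)\,dx\ \ge\ S-\E\,\cE(u)+C^{-1}\E\,\cD(u)\ \ge\ 0 .
\end{equation}
Put $\mathcal R_{N,\ell}(\tau)=S_N(\tau)+\E\Av\Theta(\tau,x/N,b_\ell(x))$. By Lemma \ref{lem:local}, $\mathcal R=\lim_\ell\limsup_N\mathcal R_{N,\ell}$. So $\mathcal R$ is measurable and bounded. The initial law is well prepared, so $\mathcal R(0)=0$.

Take any such subsequence at time $T$, and refine it so that $\Pi$ and $\omega$ exist. Compute $\mathcal R_{N,\ell}(T)-\mathcal R_{N,\ell}(0)$ from \eqref{eq:dissipation} and \eqref{eq:continuity}. Let $N\to\infty$ using \eqref{eq:weaklimit}, and then $\ell\to\infty$ using \eqref{eq:J}. This gives
\[
 S+\E\int\Theta(T,x,u)\,dx\le\Pi\big(-|\omega|^2-\ip U{D\Theta}+\partial_\tau\Theta\big).
\]
By Lemma \ref{lem:velocity} and Corollary \ref{cor:mobility},
\[
 \Pi|\omega|^2=\kappa^{-1}\Pi|U|^2,\qquad\Pi\ip UX=\kappa\lim_\ell\Pi\ip{X_\ell}\omega .
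\]
Moreover, completing the square gives
\[
 -\kappa^{-1}|U|^2-\ip U{D\Theta}\le\frac\kappa4|X-D\Theta|^2-\ip UX .
\]
Therefore
\[
 S+\E\int\Theta(T,x,u)\,dx\le\lim_\ell\lim_N\int_0^T\E\Av\Big(q(\tau,x/N,b_\ell(x))-\kappa\ip{X_\ell}{\omega^N}\Big)d\tau .
\]

Subtract $\ep_\ell(1+I_N(\tau))$ from the integrand, with $\ep_\ell\downarrow0$ sufficiently slowly. This does not change the double limit, because $\int_0^TI_N$ is bounded. For fixed $\ell$, the new integrand is bounded above uniformly in $N$ and $\tau$. For almost every $\tau$, its limit superior in $N$ is at most $C\mathcal R(\tau)$. This follows from Proposition \ref{prop:force}, Lemma \ref{lem:Q} and \eqref{eq:R}, applied along subsequences. Fatou's lemma gives
\[
 \mathcal R(T)\le C\int_0^T\mathcal R(\tau)\,d\tau .
\]
The constant is locally bounded in $T$, so Gr\"onwall's inequality gives $\mathcal R\equiv0$. By \eqref{eq:R}, every limit profile at time $\tau$ equals $v(\tau)$, and $S_N(\tau)\to\cE(v(\tau))$. \qed

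\section{Conclusion}\label{sec:conclusion}

At every fixed temperature, the order parameter of the model \eqref{eq:H} follows the harmonic map heat flow. Thermal fluctuations leave the form of the equation unchanged, and enter only through the constants \eqref{eq:kappa} and \eqref{eq:rho}.

Several questions remain. The first is to allow initial laws with excess free energy, for which Proposition \ref{prop:force} does not identify the force. The second is to treat higher dimensions, where the cutoff of Appendix \ref{app:cutoff} is not available. The third is to treat the interaction $\cosh d$ of \cite{SZ}, for which the last bound in \eqref{eq:hess} fails. The main open case is the sphere, which lacks the Gaussian and convex structure used in Sections \ref{sec:local} and \ref{sec:static} and in Proposition \ref{prop:potential}.

\appendix

\section{Construction of the cutoff}\label{app:cutoff}

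We prove Lemma \ref{lem:cutoff}. The obvious choice $\chi(\tilde w)$ need not satisfy (ii), because the conductances are unbounded. We let the cutoff vary only across well chosen surfaces, as Bella and Sch\"affner do in \cite{BeS}.

Let $k=\lceil(\log N)^{3/2}\rceil$. Partition $\T_N$ into boxes $B$ with sides between $k$ and $2k$. Let $B^*$ be the $5k$-neighborhood of $B$, and let $\tilde w_B=\Av_B\tilde w$. Call $B$ \emph{good} if $\int_{B^*}|\tilde w'|^2\le k$. Put $\chi_B=\chi(\tilde w_B)$ for good boxes, and $\chi_B=0$ for the others. At most $C\|\tilde w'\|^2/k$ boxes are not good.

By \eqref{eq:moments} and the concentration in (C2), the following holds with probability at least $1-CN^3e^{-k/C}\to1$. For every $B$ we can write $t^0=t^B+z^B$ with
\[
 \Av_{e\subset B^*}\exp\big(4\sup\nolimits_et^B\big)\le C,\qquad\|(z^B)'\|^2\le k,\qquad\Av z^B=0 .
\]
Off this event put $\chi_N=0$. On it, the Sobolev inequality gives $\|z^B\|_6\le C\sqrt k$, so $|\Av_Bz^B|\le C$.

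Suppose $\chi_B>0$. Then $y=t-t^B$ satisfies $\int_{B^*}|y'|^2\le Ck$ and $|\Av_By|\le C$. By the Poincar\'e inequality, $\Av_{B^*}y^2\le C$. For $1\le i<k$, let $\Sigma_i$ be the set of sites at $\ell^\infty$ distance $i$ from $B$. By Markov's inequality, at least half of the indices $i$ satisfy
\[
 \sum_{e\text{ touching }\Sigma_i}\|y'\|_e^2\le C,\qquad\Av_{\Sigma_i}y^2\le C,\qquad
 \sum_{e\text{ touching }\Sigma_i}\exp\big(4\sup\nolimits_et^B\big)\le Ck^2 .
\]
The two-dimensional Trudinger inequality, applied on each face, gives $\Av_{\Sigma_i}e^{4y}\le C$. By the Cauchy--Schwarz inequality, the edges from $\Sigma_i$ to $\Sigma_{i+1}$ then have total conductance at most $Ck^2$.

Let $\phi_B$ equal $1$ within distance one of $B$, and let it decrease to $0$ in equal steps across these layers of edges. Then $\sum c|\nabla\phi_B|^2\le Ck$. Define
\[
 \chi_N(x)=\int_0^1\max\{\phi_B(x):\chi_B>\lambda\}\,d\lambda ,\qquad\max\emptyset=0 .
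\]
Write $B\sim B_0$ if the two boxes are within distance $k$. If $e$ touches $B_0$, the integrand equals $1$ at both ends of $e$ for $\lambda<\chi_{B_0}$. Therefore
\[
 |\nabla_e\chi_N|\le\sum_{B\sim B_0}(\chi_B-\chi_{B_0})_+|\nabla_e\phi_B| .
\]
The Poincar\'e inequality gives $k|\tilde w_B-\tilde w_{B_0}|^2\le C\int_{B^*}|\tilde w'|^2$. Using also the bound on the number of boxes that are not good, we get
\[
 \sum c|\nabla\chi_N|^2\le Ck\sum_{B\sim B_0}|\chi_B-\chi_{B_0}|^2\le C\|\tilde w'\|^2 .
\]
This is (ii).

Recall that $\E\|\tilde w'\|^2=O(N)$. So the boxes that are not good have expected density $O(k^2/N^2)$. For fixed $\delta>0$, the same is true of the edges that lie in some $B^*$ and on which $|\tilde w-\tilde w_B|$ exceeds $\delta$. On $B_0$, the function $\chi_N$ lies between $\chi_{B_0}$ and $\max_{B\sim B_0}\chi_B$. This proves (i).

Finally, an edge touching the support of $\chi_N$ lies in $B^*$ for some good $B$ with $|\tilde w_B|\le2$. Effective resistances in a three-dimensional cube are bounded, so $|\tilde w|\le C\sqrt k=o(\log N)$ on that edge. Among these edges, those where $|\tilde w|$ exceeds $3$ have expected density $O(k^2/N^2)$. Hence the sum of $\exp(8\sup_ew_N)$ over the edges touching the support has mean $O(N^3)$. With \eqref{eq:moments}, this gives (iii). \qed

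\section{A density lemma}

The following argument is the usual finite propagation proof of essential self-adjointness; compare \cite{AKR}.

\begin{lemma}\label{lem:dense}
For large $\lambda$, the functions $(\lambda-\mathcal L)\phi$, with $\phi$ a test function, are dense in $L^2(\mu)$.
\end{lemma}

\begin{proof}
Let $g$ be a test function. For a large cube $\Lambda$, let $\mathcal L_\Lambda$ be the generator on $\Hy^\Lambda$ built from the edges inside $\Lambda$. Its curvature matrix $A^\Lambda$ satisfies \eqref{eq:hess}, so it is bounded below. The gradient of its semigroup is therefore given by damped parallel transport, $\dot W=-A^\Lambda W$; see \cite{EL}. By \eqref{eq:hess},
\[
 \frac d{d\tau}\sum_xe^{-|x|}|W_x|\le C\sum_xe^{-|x|}|W_x| .
\]
For $\lambda>C$, the smooth bounded function $\phi_\Lambda=(\lambda-\mathcal L_\Lambda)^{-1}g$ thus satisfies $|D_x\phi_\Lambda|\le C_ge^{-|x|}$, uniformly in $\Lambda$.

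The difference $\mathcal L-\mathcal L_\Lambda$ is a drift at the boundary sites of $\Lambda$, with coefficients bounded in $L^2(\mu)$. Hence $(\lambda-\mathcal L)\phi_\Lambda\to g$ in $L^2(\mu)$ as $\Lambda$ increases to $\Z^3$.

It remains to make $\phi_\Lambda$ compactly supported. Multiply it by $\chi\big(k^{-1}\sum_{x\in\Lambda}\log\cosh d(o,\sigma_x)\big)$. The resulting error in $(\lambda-\mathcal L)\phi_\Lambda$ tends to zero in $L^2(\mu)$ as $k\to\infty$. Test functions $g$ are dense in $L^2(\mu)$, so the lemma follows.
\end{proof}

\end{document}
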